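# The Furstenberg set conjecture over prime fields in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a subset of $\mathbb F_p^n$ containing $k\ge2$ points of a line in every direction has at least $c_n\,p^{(n-1)/2}k^{(n+1)/2}$ points. This is sharp up to the constant and proves a conjecture of Ruixiang Zhang. It follows from a Szemerédi–Trotter theorem for lines, valid in every dimension and over every field. We also apply that theorem to distances in $\mathbb F_p^2$.

## 1. Introduction

Throughout, $X\lesssim Y$ means $X\le CY$, with $C$ depending only on the dimension.

Blokhuis and Mazzocca [BM] determined the smallest Kakeya sets in $\mathbb F_q^2$. Dvir [D] proved that Kakeya sets in $\mathbb F_q^n$ have $\gtrsim q^n$ points, and Bukh and Chao [BC] found the sharp density $2^{1-n}$.

The more general Furstenberg problem, which also goes back to Wolff [Wo], requires only part of each line. Suppose $P\subset\mathbb F_q^n$ has at least $q^\beta$ points on some line in every direction, where $0<\beta\le1$. Counting pairs and Dvir's method give
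$$|P|\gtrsim q^{\max\{\beta+(n-1)/2,\ n\beta\}}.$$
Because of subfields, this is sharp for $q=p^2$ and $\beta=1/2$.

For prime $q=p$, Zhang [Z, §2] constructed such sets of size $\lesssim p^{(n-1)/2+(n+1)\beta/2}$ and conjectured that they are optimal. At $\beta=1/2$, where the conjectured exponent is $(3n-1)/4$, he proved the exponent $n/2+\Omega(n^{-2})$. The case $n=2$ follows from the recent Szemerédi–Trotter theorem over arbitrary fields of Lewko [L] and Miao and Xie [MX]; see also [Y]. For $n\ge3$ and $0<\beta<1$ the conjecture was, to my knowledge, open. Gan's reduction to the plane [G] concerns a different problem, with no condition on directions.

We prove the conjecture in every dimension, with no logarithmic loss.

**Theorem 1.** *Let $p$ be prime, $n\ge2$ and $2\le k\le p$. Let $\mathcal L$ be a set of lines in $\mathbb F_p^n$ with distinct directions, each containing at least $k$ points of a set $P$. Then*
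$$|P|\gtrsim |\mathcal L|\,k^{(n+1)/2}p^{-(n-1)/2}.$$
*In particular, if every direction occurs, then $|P|\gtrsim p^{(n-1)/2}k^{(n+1)/2}$.*

The case $k=p$ is Dvir's theorem for prime fields.

Theorem 1 follows from a general incidence bound. Let $K$ be an algebraically closed field of characteristic $p$, where we put $p=\infty$ in characteristic zero. For $\Lambda\ge1$, call a set of lines in $K^n$ **$\Lambda$-spread** if every irreducible variety $Y\subseteq K^n$ of dimension $m\ge2$ contains at most $\deg(Y)\Lambda^{m-1}$ of the lines. Write $I(P,\mathcal L)$ for the number of incidences.

**Theorem 2.** *Let $n\ge2$, let $\mathcal L$ be a $\Lambda$-spread set of lines in $K^n$, and let $P\subset K^n$ be finite. Put $\theta=\max(1,\Lambda/p)$. Then*
$$I(P,\mathcal L)\lesssim(\Lambda|\mathcal L|)^{\frac{n-1}{n+1}}|P|^{\frac2{n+1}}+|\mathcal L|+\theta^{4n^2}|P|.$$

For $n=2$ and $\Lambda=|\mathcal L|$, the main term is that of Szemerédi and Trotter. For $n=3$ and $\Lambda=|\mathcal L|^{1/2}$, it is that of Guth and Katz [GK]. Over $\mathbb R$, bounds of this type in all dimensions are due to Walsh [Wa2]. His proof uses polynomial partitioning, which is unavailable in positive characteristic.

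As a further application, for $A\subset\mathbb F_p^2$ let $\mathcal D(A)$ be the set of values $(x-x')^2+(y-y')^2$ with $(x,y),(x',y')\in A$.

**Theorem 3.** *Let $A\subset\mathbb F_p^2$ have $N\ge2$ points.*

1. *If $p\equiv3\pmod4$, then $|\mathcal D(A)|\gtrsim\min(N/\log N,\ p)$.*
2. *If $p\equiv1\pmod4$ and $A$ is not contained in an isotropic line, then $|\mathcal D(A)|\gtrsim\min(N/\log^2N,\ p)$.*

Thus $p\log p$ points, respectively $p\log^2p$ points, determine a positive proportion of all distances. This is the exponent $1$ predicted by the Erdős–Falconer conjecture. Some logarithm is necessary, because an integer grid has $O(N/\sqrt{\log N})$ distances.

The best published threshold I know is $p^{5/4}$ [MPPRS]. The recent preprint [Q] also studies distances over prime fields, using joints and the planar incidence theorem. I have seen only part of it, and it may overlap with Theorem 3 and with the case $n=3$ of Theorem 2. The main new results claimed here are Theorems 1 and 2 in all dimensions.

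### Method

Put $d=n-1$, and suppose each line has $k$ points of $P$. We find a line $\ell$ that is isolated from the others, in the $2d$-dimensional space of lines, by equations of weighted degrees $\rho_1\le\dots\le\rho_{2d}$ with $\prod\rho_i\lesssim(\Lambda/k)^d$.

At a point of $\ell$, the slope of $\ell$ is isolated from the other slopes through that point by equations of degrees $\delta_1\le\dots\le\delta_d$. A Wronskian argument shows that, at most points, tangent vectors to the local equations are also tangent to the global ones. Different points give independent tangent vectors, so $\delta_j\lesssim\rho_{2j-1}$. Hence $\prod\delta_j\lesssim(\Lambda/k)^{d/2}$, and this product controls the number of lines through the point.

Adjoining slope variables and expanding along the lines through a point are ideas from [L, MX]. The Wronskian count is the one used for subspace designs in [GuK]. Section 3 is in the spirit of the partial degrees and approximate complete intersections of [CP, Wa1, E], but is proved directly.

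## 2. Conventions and standard facts

A polynomial *vanishes on a line* if it vanishes identically there. We write $Z(\cdot)$ for a common zero set. For $X\subset K^N$, let $H(X;D)$ be the dimension of the space of restrictions to $X$ of polynomials of degree at most $D$. For a set of lines, we apply this to their union.

We use the following facts. In the first two, $W$ is irreducible of dimension $\tau$.

* **(F1) Bézout's inequality.** If $f$ does not vanish on $W$, the components of $W\cap Z(f)$ have dimension $\tau-1$ and total degree at most $\deg f\cdot\deg W$.
* **(F2) Chardin's bound [C].** For integers $D\ge1$, $H(W;D)\le\deg W\binom{D+\tau}{\tau}$. Hence $H(W;D)\lesssim\deg W\cdot D^\tau$ for real $D\ge1$.
* **(F3) Doubling.** If $X\subset K^N$ and $1\le D\le D'$, then $H(X;D')\lesssim(D'/D)^NH(X;D)$.

To prove (F3), take the standard monomials of the ideal of $X$ for a degree-compatible order. They are closed under division, and $H(X;D)$ counts those of degree at most $D$. Put $u=\lceil D'/D\rceil$. The map $\alpha\mapsto\lfloor\alpha/u\rfloor$ on exponents sends those of degree at most $D'$ to those of degree at most $D$, and is at most $u^N$-to-one.

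We may assume that $p$ exceeds a constant depending on $n$. Otherwise $\theta\gtrsim\Lambda$, and Theorem 2 follows from $I(P,\mathcal L)\le|P||\mathcal L|\le|P|\Lambda^{n-1}$. Theorem 3 is trivial for bounded $p$.

## 3. Isolating one line

This section concerns arbitrary lines in $K^N$. We say that differentials are *independent along a line* if they are linearly independent at its generic point.

**Lemma 4.** *Let $f_1,\dots,f_c$ have degree at most $D$. Let $T$ be a finite set of lines in $Z(f_1,\dots,f_c)$ along which the $df_j$ are independent. Each line of $T$ lies in a unique component of $Z(f_1,\dots,f_c)$, and this component has codimension $c$. For each such component $W$, some polynomial of degree at most $cD$ vanishes on exactly those lines of $T$ that are not contained in $W$.*

*Proof.* The first assertion is the Jacobian criterion.

Choose generic linear coordinates $(u,y)\in K^{N-c}\times K^c$. Then $J=\det(\partial f_j/\partial y_l)$ vanishes on no line of $T$. Also, projection to $u$ is a Noether normalization of the projective closure of each component in question. Write
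$$f_j(u,y)-f_j(u,y')=\sum_l\Gamma_{jl}(u,y,y')(y_l-y'_l),\qquad\deg\Gamma_{jl}\le D,$$
and put $\Gamma=\det(\Gamma_{jl})$. Then $\Gamma(u,y,y)=J(u,y)$. Moreover $\Gamma(u,y,y')=0$ whenever $(u,y)$ and $(u,y')$ are distinct common zeros of the $f_j$.

Since $J$ does not vanish on $W$, the extension $K(W)/K(u)$ is separable. For generic $u$, set
$$\chi(u,y)=\sum_{y':\,(u,y')\in W}\Gamma(u,y,y').$$
Thus $\chi$ is obtained by applying the field trace to the coefficients of $\Gamma$, viewed as a polynomial in $y$.

The homogeneous coordinate ring of $W$ is a graded domain, integral over the normal ring $K[u_0,u]$. So the trace of a polynomial of degree at most $m$ is a polynomial in $u$ of degree at most $m$. Hence $\chi$ is a polynomial of degree at most $cD$.

Distinct components have disjoint fibres over generic $u$. Therefore $\chi=J$ on $W$, and $\chi=0$ on the other components in question. ∎

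Fix a finite nonempty set $S$ of lines in $K^N$. A **stage of codimension $i$** consists of

* polynomials $f_1,\dots,f_i$ vanishing on all of $S$;
* an irreducible component $W$ of $Z(f_1,\dots,f_i)$;
* a nonempty set $T\subset S$ of lines in $W$, along which $df_1,\dots,df_i$ are independent;
* a polynomial $g$ vanishing on every line of $S\setminus T$ and on no line of $T$;
* a number $D\ge1$ bounding the degrees of $g$ and the $f_j$.

Then $\tau:=\dim W=N-i$. The **density** of the stage is $\nu=|T|/\deg W$. The stage is **$\eta$-full** if
$$H(T;D)\ge\eta\deg W\cdot D^\tau.$$
We say that $T$ is **$E$-dense** if every polynomial of degree at most $E$ that vanishes on $T$ also vanishes on $W$.

In the next two lemmas we are given an $\eta$-full stage. Constants, including the lower bound on $p$, may depend on $N$ and $\eta$. A new stage is called *full* if it is $\eta'$-full with $\eta'\gtrsim1$.

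Choose generic coordinates $(u,y)\in K^\tau\times K^i$, so that $J=\det(\partial f_j/\partial y_l)$ vanishes on no line of $T$. For $i=0$, take $J=1$. Cramer's rule gives derivations $X_1,\dots,X_\tau$, with polynomial coefficients of degree at most $ND$, such that
$$X_af_j=0,\qquad X_au_a=J,\qquad X_au_b=0\quad(b\ne a).$$
At a point $z\in W$ with $J(z)\ne0$, the completed local ring of $W$ is $K[[u-u(z)]]$, and $X_a$ acts on it as $J\,\partial/\partial u_a$. We will use the following observation twice.

> **(∗)** Let $z_1,\dots,z_h\in W\setminus Z(J)$. Let $\phi_1,\dots,\phi_h$ be polynomials *dual* to these points, meaning that $\phi_j(z_l)$ is $1$ for $j=l$ and $0$ otherwise. Let $G=\sum_j\phi_j^MQ_j(u)$ with $\deg Q_j<M$. If $G|_W$ vanishes to order at least $M$ at every $z_l$, then all $Q_l$ are zero.

Indeed, modulo the $M$th power of the maximal ideal at $z_l$, the polynomial $G$ is a unit times $Q_l$.

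**Lemma 5.** *Let $E\ge D$.*

*(a) We have $H(W;E)\gtrsim\deg W\cdot E^\tau$.*

*(b) (Trimming.) Suppose that $T$ is $2E$-dense, and that $\phi$ has degree at most $E$ and does not vanish on $W$. Delete from $T$ the lines on which $\phi$ vanishes, and replace $g,D$ by $g\phi,2E$. The result is a full stage.*

*Proof.* (a) This is immediate if $E<2D$. Otherwise put $M=\lfloor E/(2D)\rfloor$ and $h=H(T;D)$. The points with $J\ne0$ are Zariski dense in the union of $T$. So we can choose $h$ of them with dual polynomials of degree at most $D$. The polynomials $G$ in (∗) then have degree at most $2MD\le E$. Hence
$$H(W;E)\ge hM^\tau/\tau!\gtrsim\deg W\cdot E^\tau.$$

(b) Let $T'$ be the remaining set. If $f$ has degree at most $E$ and vanishes on $T'$, then $f\phi$ vanishes on $T$, and hence on $W$. So $f$ vanishes on $W$. Thus $H(T';E)=H(W;E)$, and (a) applies. ∎

**Lemma 6 (descent).** *Suppose $\tau\ge2$. Let $e$ be the least degree of a polynomial vanishing on $T$ but not on $W$, and put $E=\max(D,e)$. There is a full stage of codimension $i+1$, with the same $f_1,\dots,f_i$, whose data satisfy*
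$$T'\subset T,\qquad E\le D'\lesssim E,\qquad\nu'\lesssim\nu/D'.$$

*Proof.* First,
$$H(T;E)\gtrsim\deg W\cdot E^\tau.\tag{1}$$
If $e\le2D$, this follows from fullness. Otherwise $H(T;e/2)=H(W;e/2)$, and Lemma 5(a) applies.

*Step 1: many lines acquire a new differential.* Let $M$ be a large integer constant, and assume $p>M$. Let $\mathcal I$ be the space of polynomials of degree at most $(N+2)ME$ that vanish on $T$. Let $T^+$ be the set of lines of $T$ along which $df_1,\dots,df_i,df$ are independent for some $f\in\mathcal I$. Thus, for every $f\in\mathcal I$, each $X_af$ vanishes on $T\setminus T^+$.

Put $h=H(T;E)-H(T^+;E)$. We can choose $h$ points $z_l$ on lines of $T\setminus T^+$, with $J(z_l)\ne0$, and dual polynomials $\phi_j$ of degree at most $E$ that vanish on $T^+$.

Suppose that a polynomial $G$ as in (∗) vanishes on $T$. We claim that $X_{a_1}\cdots X_{a_s}G\in\mathcal I$ for all $s<M$. Its degree is at most $2ME+sND$. It vanishes on $T^+$ because it lies in the ideal $(\phi_1,\dots,\phi_h)$. It vanishes on $T\setminus T^+$ by induction on $s$. This proves the claim.

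Since $J(z_l)\ne0$ and $p>M$, the claim implies that $G|_W$ vanishes to order at least $M$ at every $z_l$. By (∗), all $Q_l$ are zero. Consequently
$$hM^\tau/\tau!\le H(T;2ME)\le C_N\,E\deg W\,(ME)^{\tau-1}.$$
The second inequality follows from (F1) and (F2), since $T$ lies in a proper section of $W$ by a polynomial of degree $e\le E$.

Thus $h\le C'_NM^{-1}\deg W\cdot E^\tau$. Fix $M$ large enough. Then (1) gives
$$H(T^+;E)\gtrsim\deg W\cdot E^\tau.\tag{2}$$

*Step 2: choosing a component.* Take a generic $f\in\mathcal I$ and put $f_{i+1}=gf$. This polynomial vanishes on $S$, and $df_{i+1}=g\,df$ on $T$. So among the lines of $T$, the differentials $df_1,\dots,df_{i+1}$ are independent exactly along those of $T^+$.

Each line of $T^+$ lies in a unique component of $Z(f_1,\dots,f_{i+1})$. This component has dimension $\tau-1$ and is a component of $W\cap Z(f_{i+1})$. Call these components $W^{(j)}$, and let the sets $T^{(j)}$ form the corresponding partition of $T^+$. By (F1),
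$$\sum_j\deg W^{(j)}\lesssim E\deg W.$$

Discard each $j$ with $H(T^{(j)};E)<c\deg W^{(j)}E^{\tau-1}$, where $c$ is a small constant. By (2), the remaining $j$ still satisfy $\sum_jH(T^{(j)};E)\gtrsim\deg W\cdot E^\tau$. By (F2), their total degree is $\gtrsim E\deg W$. One of them therefore gives a pair $(W',T')$ with
$$\frac{|T'|}{\deg W'}\lesssim\frac{\nu}{E},\qquad H(T';E)\gtrsim\deg W'\cdot E^{\tau-1}.$$

*Step 3: the polynomial $g'$.* Let $J'$ be a maximal Jacobian minor of $f_1,\dots,f_{i+1}$ in generic coordinates. It vanishes on $T\setminus T^+$ and on no line of $T^+$. Lemma 4 gives a polynomial $\chi$ vanishing on $T^+\setminus T'$ and on no line of $T'$. Put $g'=gJ'\chi$. All degrees are $\lesssim E$, so we may take $D'$ to be a constant multiple of $E$. ∎

Start with the $1$-full stage $W=K^N$, $T=S$, $g=1$, $D=1$. Apply descent $N-1$ times, trimming at most once before each descent. Write $W_i,T_i,D_i,\nu_i$ for the data in codimension $i$, before any trimming in that codimension.

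The number of steps is bounded, so all constants depend only on $N$. Trimming does not increase the density. The last variety is a single line of $S$, so $\nu_{N-1}=1$. Therefore $1=D_0\le D_1\le\dots\le D_{N-1}$, and
$$\prod_{j>i}D_j\lesssim\nu_i\qquad(0\le i\le N-1).\tag{3}$$

**Corollary 7.** *There is $C_0=C_0(n)\ge1$ with the following properties. Every $\Lambda$-spread set $\mathcal L$ in $K^n$ can be ordered so that each line meets the later lines in at most $C_0\Lambda$ points. Moreover,*
$$H(\mathcal L;2C_0\Lambda)\ge\Lambda|\mathcal L|.\tag{4}$$

*Proof.* Run the construction with $S=\mathcal L$ and no trimming. Since $W_{n-2}$ is a surface, (3) gives $D_{n-1}\lesssim\nu_{n-2}\le\Lambda$. So the final $g$ has degree at most $C_0\Lambda$ and vanishes on all lines except one. Remove that line and repeat.

Each line $\ell$ now has a polynomial $g_\ell$ of degree at most $C_0\Lambda$ that vanishes on the later lines but not on $\ell$. This proves the first assertion.

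Let $\lambda_\ell$ be a linear form that is nonconstant on $\ell$. The polynomials $g_\ell\lambda_\ell^j$ with $0\le j\le\Lambda$ are linearly independent on $\mathcal L$, which proves (4). ∎

## 4. Equations in the space of lines

Let $\mathcal L$ be $\Lambda$-spread in $K^n$, and put $d=n-1$. Take generic coordinates $(t,x)\in K\times K^d$. Each line of $\mathcal L$ is then $\{(t,a+tb)\}$, where no coordinate of the slope $b$ is zero. We identify the line with $(a,b)\in K^{2d}$.

Fix an integer $w$ with $1\le w\le\Lambda$ that is nonzero in $K$, and put
$$r=(\Lambda/w)^{1/2}\ge1.$$
By (4) and (F3), every $\mathcal L'\subset\mathcal L$ satisfies
$$H(\mathcal L';w)\gtrsim w\,r^{-2d}|\mathcal L'|.\tag{5}$$

An **equation of level $\rho$** for $\mathcal L'$ is a polynomial $F(t,x,b)$, of degree at most $w\rho$ in $(t,x)$ and at most $\rho$ in $b$, such that
$$\widehat F(t,a,b):=F(t,a+tb,b)$$
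vanishes identically in $t$ for each $(a,b)\in\mathcal L'$. Differentiating $\widehat F$ with respect to $(a,b)$ at $\ell\in\mathcal L'$ gives a linear map
$$d_\ell F:K^d\oplus K^d\to K[t].$$
Call a subspace of $K^d\oplus K^d$ **flat** if it has the form $U\oplus U$.

**Proposition 8.** *For each nonempty $\mathcal L'\subset\mathcal L$ there are a line $\ell\in\mathcal L'$, numbers $1=\rho_0\le\rho_1\le\dots\le\rho_{2d}$, and equations $F_i$ of level $\rho_i$ for $\mathcal L'$, such that the spaces $V_i=\bigcap_{1\le j\le i}\ker d_\ell F_j$ satisfy:*

1. *$\dim V_i\le2d-i$.*
2. *$\rho_1\cdots\rho_{2d}\lesssim r^{2d}$.*
3. *If $0\le i<2d$, $w\rho_i<p$, and $V_i$ is flat of dimension $2d-i$, then $\rho_{i+1}\lesssim\max(\rho_i,r)$.*

Part 3 is what allows us to avoid logarithmic losses.

*Proof.* Work in $K^{2d+1}$ with coordinates $(t,x,v)$, and write $v^w=(v_1^w,\dots,v_d^w)$. Each $(a,b)\in\mathcal L'$ has $w^d$ *lifts*, namely the lines $\{(t,a+tb,v):t\in K\}$ with $v^w=b$. Let $S$ be the set of all lifts.

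Near any point with $v_1\cdots v_d\ne0$, the functions $t$, $a=x-tv^w$ and $b=v^w$ are local coordinates. Denote the partial derivatives of a polynomial $f(t,x,v)$ in these coordinates by $f_t,f_a,f_b$. Explicitly,
$$f_t=\partial_tf+\sum_jv_j^w\partial_{x_j}f,\qquad f_{a_j}=\partial_{x_j}f,\qquad f_{b_j}=t\,\partial_{x_j}f+\frac{\partial_{v_j}f}{wv_j^{w-1}}.$$
After multiplication by $\pi=(v_1\cdots v_d)^{w-1}$, these are polynomials of degree at most $\deg f+(d+1)w$.

*The construction.* Run the construction of Section 3 on $S$. In codimension $i$, put $\rho_i=\max(1,D_i/w)$ and $E_i=2d(d+2)w\rho_i$.

For $i<2d$, let $\mathsf M_i$ be the matrix whose rows are $\pi$ times
$$(f_t,f_a,f_b),\quad(0,f_a,0),\quad(0,0,f_a),\quad(0,f_b,0),\quad(0,0,f_b),$$
for $f=f_1,\dots,f_i$. Its minors of size $i+1$ have degree at most $E_i$. If $T_i$ is $2E_i$-dense and one of these minors does not vanish on $W_i$, trim by that minor. Otherwise do not trim. Then apply descent. If $e_i$ denotes the number $e$ in that application, then
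$$D_{i+1}\lesssim\max(E_i,e_i).\tag{6}$$

The final line $\tilde\ell$ is a lift of some $\ell=(a^\circ,b^\circ)\in\mathcal L'$, say with $v=v^\circ$. Write
$$f_j=\sum_{\gamma\in\{0,\dots,w-1\}^d}v^\gamma f_{j\gamma}(t,x,v^w),\qquad\text{and put}\qquad F_j=\sum_\gamma(v^\circ)^\gamma f_{j\gamma}(t,x,b).$$
The monomials $v^\gamma$ are linearly independent on each grid $\{v:v^w=b\}$, and $f_j$ vanishes on all lifts. So every $f_{j\gamma}$, and hence $F_j$, is an equation of level $\rho_j$ for $\mathcal L'$. The total degree of $F_j(t,x,v^w)$ is at most $D_j$.

*Proof of 1.* Since the $f_{j\gamma}$ vanish on $\tilde\ell$, the functions $f_j$ and $\widehat F_j$ have the same differential at every point of $\tilde\ell$. Its $dt$ component is zero. So the independence of the $df_j$ along $\tilde\ell$ gives part 1.

*Proof of 2.* We first show that every $T\subset S$ satisfies
$$H(T;nw)\gtrsim w\,r^{-2d}|T|.\tag{7}$$
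Fix a monomial order in $v$. For each line of $\mathcal L'$, consider the set of $v$-coordinates of its lifts in $T$. This set has as many standard monomials as points, and their exponents lie in $\{0,\dots,w-1\}^d$. Let $\mathcal L_\gamma$ be the set of lines for which $v^\gamma$ is standard. Then $\sum_\gamma|\mathcal L_\gamma|=|T|$.

For each $\gamma$, choose $H(\mathcal L_\gamma;w)$ polynomials in $(t,x)$ of degree at most $w$ that are independent on $\mathcal L_\gamma$, and multiply them by $v^\gamma$.

All these products are independent on $T$. Indeed, take the largest $v^\gamma$ occurring in a nontrivial relation. Its coefficient is nonzero at some point of some line of $\mathcal L_\gamma$. Specializing $(t,x)$ to that point contradicts the fact that $v^\gamma$ is standard for that line. Now (5) gives (7).

Let $i$ be the last index with $D_i\le w$. By (7) and (F2),
$$w\,r^{-2d}|T_i|\lesssim\deg W_i\cdot w^{2d+1-i}.$$
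Hence $\nu_i\lesssim r^{2d}w^{2d-i}$, and (3) gives part 2.

*Proof of 3.* Let $V_i=U\oplus U$, where $s=\dim U\ge1$ and $i=2(d-s)$. By (6), it suffices to assume $e_i>2E_i$ and prove $e_i\lesssim wr$. Under this assumption $T_i$ is $2E_i$-dense.

On $\tilde\ell$, all rows of $\mathsf M_i$ lie in the $i$-dimensional space $0\oplus U^\perp\oplus U^\perp$. So all minors of size $i+1$ vanish on $\tilde\ell$. Since $\tilde\ell$ survived, no trimming took place in codimension $i$. Hence all these minors vanish on $W_i$.

Take $z\in\tilde\ell$ at which $df_1,\dots,df_i$ are independent. Their span at $z$ is then $0\oplus U^\perp\oplus U^\perp$. Centre the local coordinates at $z$. Split $a=(a',a'')$ and $b=(b',b'')$ according to a fixed decomposition $K^d=U\oplus U''$. Formally near $z$, the variety $W_i$ is a graph
$$a''=\Phi(t,a',b'),\qquad b''=\Psi(t,a',b'),$$
where $\Phi$ and $\Psi$ have no constant or linear terms.

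Over $K[[t,a',b']]$, the $df_j$ span the same module as the components of $da''-d\Phi$ and $db''-d\Psi$. By the vanishing of the minors, whenever this module contains $(\lambda,\alpha,\beta)$, it also contains $(0,\alpha,0)$, $(0,0,\alpha)$, $(0,\beta,0)$ and $(0,0,\beta)$. An element of the module with no $da''$ or $db''$ component is zero. Applying these two facts to the generators gives
$$\Phi_t=0,\quad\Phi_{b'}=0,\quad\Psi_t=0,\quad\Psi_{a'}=0,\quad\Phi_{a'}=\Psi_{b'}.$$
Differentiating once more shows that all second partial derivatives of $\Phi$ and $\Psi$ vanish. Thus $\Phi$ and $\Psi$ have no terms of degree less than $p$.

Define the affine spaces
$$\Pi=\{(t,x):x\in a^\circ+tb^\circ+U\},\qquad\widetilde\Pi=\Pi\times(b^\circ+U).$$
The second is given by $a''=b''=0$. For $j\le i$, the polynomial $F_j(t,x,v^w)$ vanishes on $T_i$, and hence on $W_i$. By the previous paragraph, $F_j|_{\widetilde\Pi}$ vanishes to order at least $p$ at the image of $z$. Since $\deg F_j\le D_i<p$, it vanishes identically.

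The $dF_j$ are independent at that point, and $\dim\widetilde\Pi=2s+1=2d+1-i$. So $\widetilde\Pi$ is the only component of $Z(F_1,\dots,F_i)$ through it. The finite map $(t,x,v)\mapsto(t,x,v^w)$ therefore sends $W_i$ onto $\widetilde\Pi$.

In particular, the lines of $T_i$ are lifts of lines in $\Pi$. There are at most $\Lambda^s$ lines of $\mathcal L$ in $\Pi$.

The polynomials on $\widetilde\Pi$ of degree at most $w\rho$ in $(t,x)$ and at most $\rho$ in $b$ form a space of dimension $\gtrsim(w\rho)^{s+1}\rho^s$. Being an equation for the lines in $\Pi$ imposes at most $\Lambda^s(w\rho+1)$ conditions. For $\rho=Cr$ with $C$ large, there is a nonzero solution. Substituting $b=v^w$ gives a polynomial of degree at most $2w\rho$ that vanishes on $T_i$ but not on $W_i$. Hence $e_i\lesssim wr$. ∎

## 5. The slopes through a point

Let $B\subset K^d$ be finite and let $b\in B$. Let $U(B,b;\delta)\subset K^d$ be the common kernel of the differentials at $b$ of all polynomials of degree at most $\delta$ vanishing on $B$. This space decreases as $\delta$ grows, and is eventually zero.

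Let $\delta_j(B,b)$ be the least integer $\delta$ for which it has codimension at least $j$. Then $1\le\delta_1\le\dots\le\delta_d$. These numbers do not increase when $B$ is replaced by a subset containing $b$.

**Lemma 9.** *Let $b_1,\dots,b_m\in K^d$ be distinct, and let $0\le c\le d$. Suppose that $\delta_j(\{b_l,\dots,b_m\},b_l)\le\Delta_j$ for all $l$ and all $j\le c$. Then, for $E\ge1$,*
$$H(\{b_1,\dots,b_m\};E)\lesssim\Delta_1\cdots\Delta_c\,E^{d-c}.$$

*Proof.* We show by induction on $j\le c$ that the points are covered by irreducible varieties of dimension $d-j$ and total degree at most $\Delta_1\cdots\Delta_j$. For $j=0$, use $K^d$.

Let $Y$ belong to the cover for $j-1$. Discard it if it contains none of the points. Otherwise let $b_l$ be the first point on it. There are $j$ polynomials of degree at most $\Delta_j$ that vanish on $b_l,\dots,b_m$ and have independent differentials at $b_l$. Since $\dim Y=d-j+1$, one of them does not vanish on $Y$. Intersect $Y$ with its zero set and apply (F1).

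Finally, apply (F2) to the cover for $j=c$. ∎

Put $R=\min(\Lambda,p)/w=r^2/\theta$.

**Proposition 10.** *Let $\mathcal L'$ and $\ell=(a^\circ,b^\circ)$ be as in Proposition 8. For $q\in\ell$, let $B(q)$ be the set of slopes of the lines of $\mathcal L'$ through $q$, and put $\bar\delta_j=\min(\delta_j(B(q),b^\circ),R)$. Then all but at most $8d^2w$ points $q\in\ell$ satisfy*
$$\bar\delta_1\cdots\bar\delta_d\lesssim r^d\left(\frac r{\max(\bar\delta_d,r)}\right)^{1/2}.\tag{8}$$

*Proof.* Write $q=(t_q,x_q)$ and $U_q(\delta)=U(B(q),b^\circ;\delta)$.

*Step 1: the Wronskian.* Let $F$ be an equation of level $\rho\ge1$ for $\mathcal L'$, with $w\rho<p$. We claim that all but at most $2dw$ points $q\in\ell$ satisfy
$$(-t_qu,u)\in\ker d_\ell F\qquad\text{for all }u\in U_q(4d\rho).\tag{9}$$
Expand
$$\widehat F(t_q+y,\ x_q-t_qb,\ b)=F(t_q+y,\ x_q+yb,\ b)=\sum_jy^jG_j(b).$$
Each $G_j$ vanishes on $B(q)$ and has degree at most $\rho+j$. For $j<\rho+2d$, this degree is at most $4d\rho$. Differentiating at $b^\circ$ in a direction $u\in U_q(4d\rho)$ shows that $d_\ell F(-t_qu,u)$ vanishes at $t_q$ to order at least $\rho+2d$.

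The image of $d_\ell F$ has dimension at most $2d$ and consists of polynomials of degree at most $w\rho<p$. If it is zero, (9) always holds. Otherwise choose a basis with distinct degrees. Its Wronskian is nonzero, since its leading coefficient is a nonzero multiple of the Vandermonde determinant of those degrees. The Wronskian has degree at most $2dw\rho$.

If (9) fails at $q$, some nonzero member of the image vanishes at $t_q$ to order at least $\rho+2d$. The Wronskian then vanishes there to order at least $\rho$. This proves the claim.

Apply the claim to each $F_i$ with $w\rho_i<p$. After we exclude at most $4d^2w$ points,
$$\{(-t_qu,u):u\in U_q(4d\rho_i)\}\subset V_i\qquad\text{whenever }w\rho_i<p.\tag{10}$$

*Step 2: comparing different points.* Let $V\subset K^d\oplus K^d$ have dimension at most $2s$. Suppose it contains $\{(-t_lu,u):u\in U_l\}$ for three distinct values $t_1,t_2,t_3$, where each $\dim U_l\ge s$. We claim that $V$ is flat of dimension $2s$.

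The first two subspaces meet only in zero. So $V$ is their direct sum, and $\dim U_1=\dim U_2=s$. For $u\in U_3$, write
$$(-t_3u,u)=(-t_1u_1,u_1)+(-t_2u_2,u_2),\qquad u_1\in U_1,\ u_2\in U_2.$$
This forces $u_1$ and $u_2$ to be multiples of $u$ by nonzero scalars. Hence $U_1=U_2=U_3$, which proves the claim.

Fix $j$ and put $s=d-j+1$. The inequality $\delta_j(B(q),b^\circ)>4d\rho_i$ means that $\dim U_q(4d\rho_i)\ge s$. We use this with $i=2j-1$ and $i=2j-2$. If $w\rho_i\ge p$, then $\bar\delta_j\le R\le\rho_i$. If $w\rho_i<p$, then (10) and the claim give the following.

* For $i=2j-1$ we have $\dim V_i<2s$. So $\bar\delta_j\le4d\rho_{2j-1}$ at all but two of the remaining points.
* For $i=2j-2$, either $\bar\delta_j\le4d\rho_{2j-2}$ at all but two of the remaining points, or $V_i$ is flat of dimension $2s$. In the second case, Proposition 8(3) gives $\rho_{2j-1}\lesssim\max(\rho_{2j-2},r)$.

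So, after we exclude at most $4d$ further points,
$$\bar\delta_j\lesssim\rho_{2j-1},\qquad\bar\delta_j\lesssim\max(\rho_{2j-2},r)\qquad(1\le j\le d).\tag{11}$$

*Step 3: multiplying the bounds.* Put $\sigma_j=\max(\bar\delta_j,r)$. By (11), we have $\sigma_1\lesssim r$ and $\bar\delta_d\lesssim\rho_{2d}$. For $j<d$, (11) also gives
$$\frac{\bar\delta_j\sigma_{j+1}}{\sigma_j}\lesssim\frac{\bar\delta_j\max(\rho_{2j},r)}{\sigma_j}\le\max(\rho_{2j},\bar\delta_j)\lesssim\rho_{2j}.$$
Multiplying these bounds together with the bounds $\bar\delta_j\lesssim\rho_{2j-1}$ yields
$$(\bar\delta_1\cdots\bar\delta_d)^2\,\frac{\sigma_d}{r}\lesssim\rho_1\cdots\rho_{2d}\lesssim r^{2d}.$$
This is (8). ∎

## 6. Proof of Theorem 2

Put $\kappa=d(4d+1)$.

**Proposition 11.** *If every line of $\mathcal L$ contains at least $9d^2w$ points of $P$, then*
$$w|\mathcal L|\lesssim|P|\,(r^d+\theta^\kappa).$$

*Proof.* Apply Proposition 8 to $\mathcal L$, remove the selected line, and repeat. This orders the lines so that Proposition 10 applies to each $\ell$, with $\mathcal L'$ consisting of $\ell$ and the later lines.

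Call $q\in P\cap\ell$ *good for $\ell$* if it satisfies (8). Each line has at least $w$ good points. Let $B_q$ be the set of slopes of the lines for which $q$ is good, and put $E=2C_0r^2$. We claim that
$$H(B_q;E)\lesssim r^d+\theta^\kappa.\tag{12}$$

If $\theta>r$, this follows from $H(B_q;E)\lesssim E^d\lesssim\theta^{2d}$. So assume $\theta\le r$, which gives $R\ge1$.

Assign to each slope in $B_q$ a *type* $(c;\Delta_1,\dots,\Delta_d)$. Here $c$ is the number of $j$ with $\bar\delta_j<R$, and $\Delta_j$ is the power of two in $[\bar\delta_j,2\bar\delta_j)$. The slopes of a given type, in the order above, satisfy the hypothesis of Lemma 9. Since $E\lesssim\theta R$, their contribution to $H(B_q;E)$ is
$$\lesssim\theta^{d-c}\Delta_1\cdots\Delta_d.$$

Let $\Sigma(\Delta)$ be the sum of $\Delta_1\cdots\Delta_d$ over the types that occur and have $\Delta_d=\Delta$. Summing geometric series gives $\Sigma(\Delta)\lesssim\Delta^d$. By (8), each summand is also $\lesssim r^d(r/\Delta)^{1/2}$. With $\varepsilon=1/(4d+2)$, it follows that
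$$\Sigma(\Delta)\lesssim\bigl(r^d(r/\Delta)^{1/2}\bigr)^{1-\varepsilon}\sum(\Delta_1\cdots\Delta_d)^\varepsilon\lesssim\bigl(r^d(r/\Delta)^{1/2}\bigr)^{1-\varepsilon}\Delta^{d\varepsilon}=r^d(r/\Delta)^{1/4}.$$

Use the first bound for $\Delta\le r$ and the second for $\Delta>r$. The types with $c=d$ then contribute $\lesssim r^d$ in total. The types with $c<d$ have $R\le\Delta_d<2R$, so they contribute
$$\lesssim\theta^dr^d(r/R)^{1/4}=\theta^{d+1/4}r^{d-1/4}\le r^d+\theta^\kappa.$$
For the last inequality, compare $r$ with $\theta^{4d+1}$. This proves (12).

Now let $f(t,x)$ have degree at most $2C_0\Lambda=wE$. The coefficient of $y^j$ in $f(t_q+y,x_q+yb)$ is a polynomial in $b$ of degree at most $j$. Require it to vanish on $B_q$ for all $q\in P$ and all $j\le E$. This imposes at most $(E+1)\sum_qH(B_q;E)$ linear conditions on $f$.

Under these conditions, the restriction of $f$ to each line has at least $w$ zeros of order greater than $E$, so it is zero. By (4) and (12),
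$$\Lambda|\mathcal L|\le H(\mathcal L;2C_0\Lambda)\le(E+1)\sum_qH(B_q;E)\lesssim r^2|P|(r^d+\theta^\kappa).$$
Since $\Lambda=wr^2$, the proposition follows. ∎

*Proof of Theorem 2.* Put $C_1=\max(9d^2,2C_0)$. The lines with fewer than $4C_1$ points of $P$ contribute $\lesssim|\mathcal L|$ incidences.

The lines with more than $2C_0\Lambda$ points contribute at most $2|P|$. Indeed, in the order of Corollary 7, at least half of the points of $P$ on such a line lie on no later line.

For a power of two $k$ with $2C_1\le k\le2C_0\Lambda$, let $I_k$ count the incidences on lines with at least $k$ and fewer than $2k$ points. Apply Proposition 11 to these lines, choosing $w\in\{\lfloor k/C_1\rfloor,\lfloor k/C_1\rfloor-1\}$ nonzero in $K$. We obtain
$$I_k\lesssim\min\bigl(k|\mathcal L|,\ |P|(\Lambda/k)^{d/2}+|P|\theta^\kappa\bigr).$$

There are $O(1+\log\theta)$ values of $k$ with $(\Lambda/k)^{d/2}<\theta^\kappa$. They contribute $\lesssim\theta^{\kappa+1}|P|\le\theta^{4n^2}|P|$. The other values contribute
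$$\lesssim\sum_k\min\bigl(k|\mathcal L|,\ |P|(\Lambda/k)^{d/2}\bigr)\lesssim(\Lambda|\mathcal L|)^{\frac d{d+2}}|P|^{\frac2{d+2}}.\qquad∎$$

## 7. Proof of Theorem 1

An irreducible affine variety $Z$ of dimension $j$ has at most $\deg Z\cdot p^j$ points over $\mathbb F_p$. This follows by induction from (F1), by cutting with $x_i^p-x_i$ for a coordinate $x_i$ that is nonconstant on $Z$.

After permuting coordinates and keeping at least a $1/n$ fraction of the lines, we may assume that their directions are $(1,b)$, with distinct $b\in\mathbb F_p^{n-1}$.

Let $Y\subset\overline{\mathbb F}_p^{\,n}$ be irreducible of dimension $m\ge2$. Its section at infinity has dimension $m-1$ and degree at most $\deg Y$. This section contains the direction of every line in $Y$. So $Y$ contains at most $\deg Y\cdot p^{m-1}$ of our lines, and the family is $p$-spread. Theorem 2 gives
$$k|\mathcal L|\lesssim(p|\mathcal L|)^{\frac{n-1}{n+1}}|P|^{\frac2{n+1}}+|\mathcal L|+|P|.$$

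Suppose $k$ exceeds a large constant. Then the middle term can be absorbed. If the first term dominates, rearranging gives the theorem. If the last term dominates, then $|P|\gtrsim k|\mathcal L|$, which is stronger because $k\le p$.

For bounded $k\ge2$, use $|\mathcal L|\le\min(|P|^2,p^{n-1})\le|P|\,p^{(n-1)/2}$. ∎

## 8. Proof of Theorem 3

We use the Elekes–Sharir reduction, as in [GK], over $K=\overline{\mathbb F}_p$. A *grid of side $h$* is a set $X\times Y\subset K^2$ with $|X|,|Y|\le h$.

**Lemma 12.** *Consider lines $\{(t,a+tb)\}$ in $K^3$ whose slopes $b$ lie in a grid of side $h$. Suppose that, for each slope, the intercepts $a$ lie in a grid of side $\mu$. Then the lines are $h\mu$-spread.*

*Proof.* There are at most $(h\mu)^2$ lines, so it suffices to consider a surface $Z(f)$ of degree $\delta$. Let $f_\delta$ be the top homogeneous part of $f$.

We use the Schwartz–Zippel lemma with multiplicities [DKSS]: on a grid of side $h$, the multiplicities of a nonzero polynomial in two variables sum to at most $h$ times its degree.

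For a slope $b$, let $t^{\delta-m_b}c_b(a)$ be the leading term of $f(t,a+tb)$ as a polynomial in $t$. Then $c_b\ne0$ and $\deg c_b\le m_b$. So at most $m_b\mu$ of our lines of slope $b$ lie in $Z(f)$.

Every term of $f_\delta(1,b+a)$ has degree at least $m_b$ in $a$. So the nonzero polynomial $f_\delta(1,\cdot)$ has multiplicity at least $m_b$ at $b$. Hence $\sum_bm_b\le\delta h$, and $Z(f)$ contains at most $\delta h\mu$ of the lines. ∎

Use the coordinates $a_1=x+\sqrt{-1}\,y$ and $a_2=x-\sqrt{-1}\,y$. The distance between $a$ and $a'$ is then $(a_1-a_1')(a_2-a_2')$. A *column* is a line on which $a_1$ is constant.

Call $A$ **balanced** if, for some integer $\mu\ge1$, each column meeting $A$ contains more than $\mu/2$ and at most $\mu$ of its points. If $h$ columns meet $A$, this gives $h\mu\le2N$ and $\mu\le2\min(N,p)$.

**Proposition 13.** *Let $A\subset\mathbb F_p^2$ be balanced, with $N\ge2$ points, and put $\Theta=\max(1,N/p)$. Let $\mathcal E$ be the number of $(a,a',c,c')\in A^4$ such that $a,a'$ and $c,c'$ have the same nonzero distance. Then*
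$$\mathcal E\lesssim N^3(\log N+\Theta).$$

*Proof.* Let $\mathcal L$ consist of the $N^2$ distinct lines
$$\ell_{a,c}=\{(t,\ c_2-ta_1,\ a_2-tc_1)\},\qquad a,c\in A.$$
For a quadruple counted by $\mathcal E$, the lines $\ell_{a,c}$ and $\ell_{a',c'}$ meet at height
$$t=\frac{c_2-c_2'}{a_1-a_1'}=\frac{a_2-a_2'}{c_1-c_1'}\ne0.$$
If $p\equiv1\pmod4$, then $t\in\mathbb F_p^\times$. If $p\equiv3\pmod4$, then Frobenius exchanges the two coordinates, so $t^{p+1}=1$. In either case there are at most $p+1$ possible heights.

Let $P$ be the set of these intersection points, and let $m_q$ be the number of lines through $q\in P$. Then $\mathcal E\le\sum_qm_q^2$. Also $2\le m_q\le N$, since $q$ and $a$ determine $c$.

By Lemma 12, $\mathcal L$ is $2N$-spread. Corollary 7 gives $\sum_q(m_q-1)\lesssim N^3$, while counting heights gives $\sum_qm_q\le(p+1)N^2$. Hence $\sum_qm_q\lesssim N^3/\Theta$. The points with $m_q\lesssim\Theta^2$ therefore contribute $\lesssim N^3\Theta$ to $\sum_qm_q^2$.

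For the other points, let $1\le j\le2\Theta$ be an integer. Split the grid of slopes into at most $j^2$ grids of side $\lceil h/j\rceil$. We have $\lceil h/j\rceil\mu\le6N/j$. So each resulting family is $(6N/j)$-spread and has at most $(6N/j)^2$ lines.

Let $P_m=\{q\in P:m_q\ge m\}$. Summing Theorem 2 over these families gives
$$m|P_m|\lesssim(jN^3|P_m|)^{1/2}+N^2+\Theta^2(\Theta/j)^{34}|P_m|.$$
Take $m=C\Theta^2y$, where $C$ is a large constant and $y\ge1$, and take $j=\lceil\Theta y^{-1/34}\rceil$. The last term is then absorbed, and
$$m^2|P_m|\lesssim N^3(1+\Theta y^{-1/34})+N^2m.$$
Summing over powers of two $y$ with $m\le N$ completes the proof. ∎

Suppose that $A$ is balanced and that at least half of its ordered pairs have nonzero distance. By Cauchy–Schwarz and Proposition 13,
$$|\mathcal D(A)|\ge\frac{N^4}{4\mathcal E}\gtrsim\min(N/\log N,\ p).\tag{13}$$

If $p\equiv3\pmod4$, distinct points have nonzero distance, and every set is balanced with $\mu=1$. This proves part 1.

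If $p\equiv1\pmod4$, sorting the columns dyadically by size gives a balanced subset $A'$ with $|A'|\gtrsim N/\log N$. If every isotropic line contains fewer than $|A'|/4$ points of $A'$, then (13) applies to $A'$. Otherwise, take an isotropic line with at least $|A'|/4$ points of $A'$, and a point of $A$ outside it. The distances from that point to the points of the line are all different, so $|\mathcal D(A)|\ge|A'|/4$. This proves part 2. ∎
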